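\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[a4paper,textwidth=145mm,textheight=230mm,centering]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dF}{\dim_{\mathrm F}}
\newcommand{\dH}{\dim_{\mathrm H}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bz}{\mathbf{z}}
\title{Self-affine Salem sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\raggedbottom
\begin{abstract}
A Salem set carries measures whose Fourier transforms decay as fast as its Hausdorff dimension permits. Power decay is known for large classes of self-affine measures, but it has remained open whether a self-affine set of non-integer dimension can be a Salem set. We show that it can. For every $d\ge2$ and every $1\le s\le d$, we construct a self-affine Salem set of dimension $s$ in $\R^d$, strongly separated when $s<d$. Four explicit maps of the plane give an example of dimension $4/3$. The same method yields an exact formula for the Fourier dimension on a non-empty open set of planar affine systems. The cylinders of each generation share out the available orientations, so that any given frequency sees very few of them.
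\end{abstract}
\maketitle

\section{Introduction}
The Hausdorff dimension of a set limits the Fourier decay of the measures that it supports. Salem \cite{Salem} proved that certain random Cantor sets reach this limit, and Kahane \cite{Kahane} found many more examples among images under Gaussian processes. Such results give no information about a set specified in advance, such as the attractor of finitely many contractions. The Fourier analysis of these attractors is surveyed in \cite{Sahlsten}.

Write $\widehat\mu(\xi)=\int e^{-2\pi i\xi\cdot x}\dd\mu(x)$. The Fourier dimension $\dF E$ of a compact set $E\subset\R^d$ is the supremum of those $z\in[0,d]$ for which some probability measure on $E$ satisfies $|\widehat\mu(\xi)|\le C|\xi|^{-z/2}$. One always has $\dF E\le\dH E$ (see \cite[Section~3.6]{Mattila}), and $E$ is a \emph{Salem set} if equality holds. A non-empty compact set is \emph{self-affine} if
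\[
 E=T_1(E)\cup\dots\cup T_K(E)
\]
for invertible affine contractions $T_ix=A_ix+b_i$. It is \emph{strongly separated} if the union is disjoint. For a finite word $w$, we denote by $T_w$ and $A_w$ the corresponding compositions, and call $T_w(E)$ a cylinder.

Deterministic Salem sets of non-integer dimension were obtained from Diophantine approximation by Kaufman \cite{Kaufman} and by Fraser and Hambrook \cite{FH}, and recently from Moran constructions by Lai, Shi and Xie \cite{LSX}. None of these constructions iterates a fixed finite family of maps. For self-affine sets there are general formulas for the Hausdorff dimension \cite{Falconer,BHR}, but much less is known about the Fourier dimension. Li and Sahlsten \cite{LS} proved power decay of self-affine measures under irreducibility and non-compactness assumptions on the linear parts, and Solomyak \cite{Solomyak} did so for typical homogeneous systems. For non-linear systems, power decay was established in \cite{JS,BD}, among other works, and explicit exponents appear in \cite{BY,LeS}. None of these estimates reaches the Salem exponent, although \cite[Figure~1]{Sahlsten} gives numerical evidence that a non-linear attractor may come close to it.

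Cubes and arcs of parabolas are self-affine Salem sets. To our knowledge, it has been open whether there is any example of non-integer dimension.

There is a geometric constraint on such an example. If $|\widehat\mu(\xi)|\le C|\xi|^{-z}$ with $0<z<1$, then every slab $S$ of width $\delta$ and unit normal $e$ satisfies
\begin{equation}\label{eq:slab}
 \mu(S)\le C'\delta\int_{|\rho|\le1/\delta}|\widehat\mu(\rho e)|\dd\rho\le C''\delta^{z}.
\end{equation}
A Salem set of dimension $s<2$ therefore cannot be covered by much fewer than $\delta^{-s/2}$ such slabs, whereas the cylinders of a self-affine set tend to be very flat. We find examples by making the cylinders exactly as flat as the Salem property allows.

\begin{theorem}\label{thm:main}
For every $d\ge2$ and every $1\le s\le d$, there is a self-affine set $E\subset\R^d$ with
\[
 \dF E=\dH E=s.
\]
If $s<d$, it can be taken to be strongly separated. Moreover, the attractor of the four maps
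\begin{equation}\label{eq:four}
 T_a(x,y)=\Bigl(\frac{x+\lfloor a/2\rfloor}{2},\frac{y+ax}{8}\Bigr),\qquad a=0,1,2,3,
\end{equation}
is a Salem set of dimension $4/3$, and its self-affine measure with equal weights satisfies $|\widehat\mu(\xi)|\le C_\varepsilon|\xi|^{-2/3+\varepsilon}$ for all $\varepsilon>0$ and $|\xi|\ge1$.
\end{theorem}

For general $s$, the measures that we place on $E$ are not themselves self-affine. We make no assertion about $0<s<1$, where the cylinders no longer resemble segments or plates.

The linear parts in Theorem~\ref{thm:main} are chosen to satisfy an exact balance. Away from this balance, the method still determines the Fourier dimension. Let $\sigma_1(A)\ge\sigma_2(A)$ be the singular values of a $2\times2$ matrix, let $\ell(A)$ be its smallest row sum, and put $Q=[0,\infty)^2$. For a planar system with $K\ge2$ maps, define
\[
 t=\inf\Bigl\{z>0:\sum_w\sigma_2(A_w)^z<\infty\Bigr\},
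\]
where the sum runs over all finite words.

\begin{theorem}\label{thm:formula}
Let $E\subset\R^2$ be a strongly separated self-affine set whose matrices $A_i$ have positive entries. Suppose that the cones $A_iQ$ meet pairwise only at the origin, that the same is true of the cones $A_i^{\mathsf T}Q$, and that
\begin{equation}\label{eq:thin}
 |\det A_i|^{2t-1}<\ell(A_i)^{2t+2},\qquad i=1,\dots,K.
\end{equation}
Then $\dF E=2t$. For all large $K$, these hypotheses hold on a non-empty open set of systems $(A_i,b_i)_{i=1}^K$.
\end{theorem}

Separation of cones goes back to the work of Hueter and Lalley \cite{HL} on Hausdorff dimension. The inequality $\dF E\le2t$ is an easy consequence of \eqref{eq:slab}; see \cite{Fraser} for a study of obstructions arising from flatness. The content of Theorem~\ref{thm:formula} is the reverse inequality.

\subsection*{Idea of the proof}
We borrow an idea from projection theory. To build Frostman measures with badly integrable projections, Orponen \cite{Orponen} used blocks of about $\delta^{-s/2}$ segments of length $\delta^{1-s/2}$ and thickness $\delta$, one in each distinguishable direction. Repeating a block inside every parent incurs a loss. Vergara \cite{Vergara} removed this loss, and so reached the endpoint exponent, by giving different orientations to different parents in such a way that the whole generation forms one angular grid.

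In \cite{Vergara} the grid guarantees that each direction is taken by at least one segment. We use the complementary fact that it is taken by at most one. The Fourier transform of a segment is concentrated near the normal line, as in Oberlin's proof that planar Kakeya sets have full Fourier dimension \cite{Oberlin} (see also \cite{FHK}). A frequency of size $1/\delta$ thus sees essentially one segment, whose mass $\delta^{s/2}$ is precisely the Salem bound. No cancellation between different segments is needed. Finitely many affine maps can share out the orientations at all generations at once: a composition of suitable shears writes the address of a cylinder into the digits of its slope.

Two further ingredients give the full range of $d$ and $s$. In higher codimension the slopes are vectors, and all their one-dimensional projections must be well spread. We arrange this by inserting an irrational rotation and applying a theorem of Shmerkin \cite{Shmerkin}. For general $s$, the children of a plate cannot tile it. We let them overlap with almost constant multiplicity, and divide the mass by a smooth partition of unity.

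We write $X\lesssim Y$ for $X\le CY$, and $X\asymp Y$ if also $Y\lesssim X$. Unless stated otherwise, constants may depend on the system of maps and on fixed auxiliary parameters such as $\varepsilon$. They never depend on the generation, the word or the frequency. We put $[N]=\{0,\dots,N-1\}$.

\section{A counting lemma for the slopes}
\begin{lemma}\label{lem:slopes}
Let $N\ge2$ and $m\ge1$. There are an orthogonal map $O$ of $\R^m$ and a non-zero vector $u\in\R^m$ such that the vectors
\[
 v_w=\sum_{j=0}^{n-1}w_jN^{-j}O^ju,\qquad w\in[N]^n,
\]
have the following property. For every $\varepsilon>0$ there is $C_\varepsilon$ such that
\begin{equation}\label{eq:count}
 \#\{w\in[N]^n:e\cdot v_w\in I\}\le C_\varepsilon N^{\varepsilon n}
\end{equation}
for all $n\ge0$, all unit vectors $e$ and all intervals $I$ of length $N^{-n}$. If $m=1$, one can take $O=1$.
\end{lemma}

We shall use \cite[Theorem~1.11]{Shmerkin}, which reads as follows. Let $\Theta$ be a continuous uniquely ergodic map of a compact metric space $X$, with invariant measure $\mathbb P$, and let $0<\rho<1$. For $x\in X$, let $\Delta(x)$ be a finitely supported probability measure on a fixed compact interval, with a bounded number of atoms. Let $\gamma_x$ be the law of $\sum_{j\ge0}\rho^jY_j$, where the $Y_j$ are independent with laws $\Delta(\Theta^jx)$. Assume that:
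\begin{enumerate}
\item[(a)] every $\gamma_x$ is non-atomic;
\item[(b)] the measure $\gamma_x$, and the number, positions and masses of the atoms of $\Delta(x)$, are continuous in $x$ at $\mathbb P$-almost every point;
\item[(c)] for $\mathbb P$-almost every $x$ there is $M$ such that, for infinitely many $n$, distinct choices of the atoms $Y_0,\dots,Y_{n-1}$ give $\rho^{Mn}$-separated values of $\sum_{j<n}\rho^jY_j$.
\end{enumerate}
Then, for every $p>1$ and every $x\in X$,
\begin{equation}\label{eq:shmerkin}
 \lim_{j\to\infty}\frac{\log\sum_{I\in\mathcal D_j}\gamma_x(I)^p}{(p-1)\log2^{-j}}
 =\min\Bigl\{1,\frac{\int\log\|\Delta\|_p^p\dd\mathbb P}{(p-1)\log\rho}\Bigr\}.
\end{equation}
Here $\mathcal D_j$ is the family of dyadic intervals of length $2^{-j}$, and $\|\Delta\|_p^p$ is the sum of the $p$-th powers of the masses of the atoms.

\begin{proof}[Proof of Lemma~\ref{lem:slopes}]
Identify $\R^m$ with $\mathbb C^l\times\R^{m-2l}$, where $l=\lfloor m/2\rfloor$, and take $u=(1,\dots,1)$. Let $O$ multiply the complex coordinates by $e^{2\pi i\varphi_1},\dots,e^{2\pi i\varphi_l}$, with $1,\varphi_1,\dots,\varphi_l$ rationally independent, and fix the real coordinate if there is one. If $w,w'\in[N]^n$ first differ in position $j$, then every coordinate of $v_w-v_{w'}$ has modulus at least
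\begin{equation}\label{eq:sep}
 N^{-j}-(N-1)\sum_{i=j+1}^{n-1}N^{-i}=N^{1-n}.
\end{equation}
Let $Z_n(e)$ be the maximum over $I$ of the left side of \eqref{eq:count}. We first show that $Z_n(e)\le N^{o(n)}$ for each fixed $e$. If all complex coordinates of $e$ vanish, then $Z_n(e)=1$ by \eqref{eq:sep}.

Suppose that some complex coordinate $e_\nu$ is non-zero. Let $X$ be the closure of the powers of $O$. It is the full $l$-torus acting on the complex coordinates, and $\Theta U=OU$ is minimal and uniquely ergodic, with Haar measure $\mathbb P$. Take $\rho=1/N$, and let $\Delta(U)$ be the law of $a\,(e\cdot Uu)$ with $a$ uniform in $[N]$. For $y\in\R^m$, the dependence of $e\cdot Uy$ on the $\nu$-th angle of $U$ is a constant plus a sinusoid of amplitude $|e_\nu||y_\nu|$. Hence, if $y_\nu\ne0$,
\[
 \mathbb P\{U:|e\cdot Uy|\le\delta\}\lesssim\bigl(\delta/(|e_\nu||y_\nu|)\bigr)^{1/2}.
\]
Apply this with $y=v_w-v_{w'}$ and $\delta=N^{-7n}$. By \eqref{eq:sep}, a union bound over the pairs of words and the Borel--Cantelli lemma give (c). With $y=u$, we see that the closed set $\{e\cdot Uu=0\}$ is null, which gives (b). By minimality, every orbit lies outside this set infinitely often, and at those times all atoms of $\Delta$ have mass $1/N$. L\'evy's criterion, that a convergent infinite convolution is non-atomic when the product of the largest masses of its factors is zero, now gives (a).

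The right side of \eqref{eq:shmerkin} equals $1$. Taking $p$ large, we obtain $\gamma_{\mathrm{Id}}(I)\le|I|^{1-o(1)}$, uniformly over intervals, as $|I|\to0$. Each word counted in \eqref{eq:count} contributes mass $N^{-n}$ to the $CN^{-n}$-neighbourhood of $I$. Thus $Z_n(e)\le N^{o(n)}$.

It remains to make the bound uniform in $e$. We have $|v_w|\le N|u|$, and $v_{ww'}=v_w+N^{-n}O^nv_{w'}$ for $w\in[N]^n$. With $C_1=2N|u|+2$, it follows that
\begin{gather*}
 Z_{n+n'}(e)\le C_1Z_n(e)Z_{n'}(O^{-n}e),\\
 Z_n(e')\le C_1Z_n(e)\quad\text{if }|e-e'|\le N^{-n}.
\end{gather*}
For each $e$, choose $n(e)\ge1$ with $C_1^2Z_{n(e)}(e)\le N^{\varepsilon n(e)}$. By the second inequality and compactness of the sphere, there is $n_*$ such that every $e$ satisfies $C_1Z_j(e)\le N^{\varepsilon j}$ for some $1\le j\le n_*$. The first inequality and induction on $n$ then give $Z_n(e)\le N^{n_*}N^{\varepsilon n}$ for all $n$ and $e$.
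\end{proof}

\section{Refining a generation of plates}\label{sec:refine}
A cube settles the case $s=d$, so fix $1\le s<d$. Set
\[
 k=\lfloor s/2\rfloor+1,\qquad m=d-k,\qquad \kappa=k-s/2\in(0,1].
\]
Then $k\le s$, with equality only for $s\in\{1,2\}$, and so $m\ge1$. For a large integer $q$, put
\begin{equation}\label{eq:param}
 N=q^2,\qquad\beta=N^{-2k/s},\qquad\alpha=N\beta,\qquad\text{so that}\quad\alpha^k=\beta^\kappa.
\end{equation}
We have $N\alpha=N^{2(s-k)/s}\ge1$, and we may assume $\alpha\le1/4$. The cylinders of generation $n$ will be $k$-dimensional plates of width $\alpha^n$ and thickness $\beta^n$. In this section we assume $s\notin\{1,2\}$; these two values are treated in Section~\ref{sec:iterate}.

We begin with the translations along the plates. The $L^1$ estimate in the next proof is of a kind familiar from the study of numbers with missing digits (see \cite{Maynard}).

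\begin{lemma}\label{lem:unity}
For all large $q$, there are numbers $0=c_0<\dots<c_{N-1}\le q$ with gaps at least $1/(2q)$, a probability density $\chi\in C_c^\infty(\R)$ and a constant $B\ge1$ with the following property. Let $S_a(x)=\alpha x+c_a$. For every large $r$, there is $h_r\in C_c^\infty(\R)$ with $0\le h_r\le B$ and
\begin{equation}\label{eq:unity}
 \chi=h_r\,(N\alpha)^{-r}\sum_{w\in[N]^r}\chi\circ S_w^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
We take for the $c_a$ the numbers $i+\theta j$ with $i,j\in[q]$, where $\theta\in[1/(2q),1/q]$ is to be chosen. They have the required gaps. Let
\[
 g(x)=\min\Bigl\{1,\frac1{2q\operatorname{dist}(x,\mathbb Z)}\Bigr\},\qquad
 P(\eta)=\prod_{j\ge1}g(\alpha^j\eta),\qquad G(\eta)=P(\eta)P(\theta\eta).
\]
Summing two geometric series shows that $D(\eta)=N^{-1}\sum_ae^{-2\pi ic_a\eta}$ satisfies $|D(\eta)|\le g(\eta)g(\theta\eta)$.

We claim that $G$ is integrable for almost every $\theta$. Let $P_n$ equal $P$ on $[-\alpha^{-n},\alpha^{-n}]$ and zero elsewhere, and let $J_n=\sum_{l\in\mathbb Z}\sup_{[l,l+1]}P_n$. Then $J_0\le4$ and $P_n(\eta)=g(\alpha\eta)P_{n-1}(\alpha\eta)$. The suprema of $g$ on the intervals $\alpha[l,l+1]$ that meet a given unit interval add up to at most
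\[
 \Gamma=C_0\Bigl(1+\frac{\log q}{\alpha q}\Bigr),
\]
with $C_0$ absolute. Hence $J_n\le\Gamma J_{n-1}$, and $\int P_n\le4\Gamma^n$. Integrating first in $\theta$, we get
\[
 \int_{\alpha^{1-n}<|\eta|\le\alpha^{-n}}\int_{1/(2q)}^{1/q}P(\eta)P(\theta\eta)\dd\theta\dd\eta\le16\,\alpha^{n-1}\Gamma^{2n}.
\]
Now $\alpha\Gamma^2\le2C_0^2(\alpha+(\log q)^2/(N\alpha))$. Since $s>k$, the number $N\alpha$ is a positive power of $q$, so $\alpha\Gamma^2<1$ for large $q$. Summing in $n$ proves the claim. Fix such a $\theta$.

The product $\prod_{j\ge0}D(\alpha^j\eta)$ is the Fourier transform of a probability measure, and its modulus is at most $G$. This measure therefore has a continuous density $f$. Choose a compact interval $I_0$ of positive length on which $f>0$, and a smooth probability density $\chi$ supported in $I_0$. The function $F_r=(N\alpha)^{-r}\sum_{w\in[N]^r}\chi\circ S_w^{-1}$ satisfies
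\[
 \widehat{F_r}(\eta)=\widehat\chi(\alpha^r\eta)\prod_{j=0}^{r-1}D(\alpha^j\eta),\qquad
 |\widehat{F_r}(\eta)|\le\frac{|\widehat\chi(\alpha^r\eta)|}{G(\alpha^{r-1}\eta)}\,G(\eta).
\]
Since $g\ge1/q$ everywhere and $g=1$ near the origin, $1/G$ grows at most polynomially. Thus $|\widehat{F_r}|\lesssim G$ uniformly in $r$. By dominated convergence and Fourier inversion, $F_r\to f$ uniformly. For large $r$ we have $F_r\ge\frac12\min_{I_0}f$ on $I_0$, and we take $h_r=\chi/F_r$ on $I_0$ and $h_r=0$ elsewhere.
\end{proof}

Let $O$ and $u$ be given by Lemma~\ref{lem:slopes}. Rescaling $u$ affects only the constant in \eqref{eq:count}, so we may assume that $|u|=1/(kN)$. Then $|v_w|\le1/k$ for all $w$. For $\ba=(a_1,\dots,a_k)$ in the alphabet $\mathcal A=[N]^k$, define $S_\ba x=(S_{a_1}x_1,\dots,S_{a_k}x_k)$ and
\begin{equation}\label{eq:ifs}
 T_\ba(x,y)=\bigl(S_\ba x,\ \beta Oy+\alpha(\ba\cdot x)u+b_\ba\bigr),\qquad(x,y)\in\R^k\times\R^m.
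\end{equation}
The vectors $b_\ba\in\R^m$ are arbitrary for now. These maps are invertible and have Lipschitz constant at most $3\alpha<1$. Let $E$ be their attractor.

A word $\bw\in\mathcal A^n$ consists of $k$ rows $w^1,\dots,w^k\in[N]^n$. By induction,
\begin{equation}\label{eq:linear}
 A_\bw(x,y)=\Bigl(\alpha^nx,\ \beta^nO^ny+\alpha^n\sum_{i=1}^kx_iv_{w^i}\Bigr).
\end{equation}
Thus the slopes of a cylinder record its whole address. For $\xi=(\eta,\tau)\in\R^k\times\R^m$, we have
\begin{equation}\label{eq:dual}
 A_\bw^{\mathsf T}\xi=(\eta_\bw,\beta^nO^{-n}\tau),\qquad
 \eta_\bw=\alpha^n\bigl(\eta_i+\tau\cdot v_{w^i}\bigr)_{i=1}^k.
\end{equation}

Fix $0<\varepsilon<1/2$, and choose $r$ so large that Lemma~\ref{lem:unity} applies and $B^k\le N^{\varepsilon r}$. We use only generations $n$ divisible by $r$. On $\R^k$, write $\chi(x)=\prod_i\chi(x_i)$ and $h(x)=\prod_ih_r(x_i)$. Define weights recursively by
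\[
 \psi_\varnothing=1,\qquad\psi_{\bw\bz}=(\psi_\bw h)\circ S_\bz\quad(\bz\in\mathcal A^r),\qquad\phi_\bw=\psi_\bw\chi.
\]
Multiplying the $k$-fold tensor product of \eqref{eq:unity} by $\psi_\bw$ gives
\begin{equation}\label{eq:refine}
 \phi_\bw=(N\alpha)^{-kr}\sum_{\bz\in\mathcal A^r}\phi_{\bw\bz}\circ S_\bz^{-1}.
\end{equation}
For $\bw\in\mathcal A^n$, the function $\psi_\bw$ is a product of $n/r$ copies of $h$, each composed with a contracting homothety. A derivative of order at most $k$ falls on at most $k$ of them, so
\begin{equation}\label{eq:smooth}
 \|\phi_\bw\|_{C^k}\lesssim(1+n)^kB^{kn/r}\lesssim N^{2\varepsilon n}.
\end{equation}
Let $\lambda_\bw$ be the measure with density $\phi_\bw$ on $\R^k\times\{0\}$, and set
\[
 \mu_n=N^{-kn}\sum_{\bw\in\mathcal A^n}(T_\bw)_\#\lambda_\bw.
\]
By \eqref{eq:refine}, every $\mu_n$ is a probability measure.

Passing from $\mu_n$ to $\mu_{n+r}$ replaces each $\lambda_\bw$ by $\lambda_\bw'=N^{-kr}\sum_\bz(T_\bz)_\#\lambda_{\bw\bz}$. We can write $T_\bz(x,0)=(S_\bz x,L_\bz(S_\bz x))$ for finitely many affine maps $L_\bz$. By \eqref{eq:refine}, the value of $\widehat{\lambda_\bw'}-\widehat{\lambda_\bw}$ at $(\eta',\tau')$ is
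\[
 (N\alpha)^{-kr}\sum_{\bz\in\mathcal A^r}\int e^{-2\pi i\eta'\cdot x}\bigl(e^{-2\pi i\tau'\cdot L_\bz(x)}-1\bigr)\phi_{\bw\bz}(S_\bz^{-1}x)\dd x.
\]
The integrands are supported in a fixed ball. If $|\tau'|\le1$, the factor in parentheses has $C^k$ norm $\lesssim|\tau'|$ on that ball. Integration by parts and \eqref{eq:smooth} give, for $|\tau'|\le1$,
\begin{equation}\label{eq:plate}
\begin{aligned}
 |\widehat{\lambda_\bw}(\eta',\tau')|&\lesssim N^{2\varepsilon n}(1+|\eta'|)^{-k},\\
 |(\widehat{\lambda_\bw'}-\widehat{\lambda_\bw})(\eta',\tau')|&\lesssim N^{2\varepsilon n}|\tau'|(1+|\eta'|)^{-k}.
\end{aligned}
\end{equation}
Put $\Sigma_n=N^{-kn}\sum_{\bw\in\mathcal A^n}(1+|\eta_\bw|)^{-k}\le1$. By \eqref{eq:dual} and \eqref{eq:plate}, whenever $\beta^n|\tau|\le1$,
\begin{equation}\label{eq:step}
 |\widehat{\mu_n}(\xi)|\lesssim N^{2\varepsilon n}\Sigma_n,\qquad
 |\widehat{\mu_{n+r}}(\xi)-\widehat{\mu_n}(\xi)|\lesssim N^{2\varepsilon n}\beta^n|\tau|\,\Sigma_n.
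\end{equation}

We now use the distribution of the slopes to show that, for $\xi\ne0$ and $\beta^n|\tau|\le1$,
\begin{equation}\label{eq:sigma}
 \Sigma_n\lesssim N^{(k+1)\varepsilon n}(\alpha^n|\xi|)^{-k}.
\end{equation}
If $|\eta|\ge2|\tau|$, then $|\eta_\bw|\ge\alpha^n|\eta|/2$ for every $\bw$, and \eqref{eq:sigma} follows. Otherwise $|\tau|\asymp|\xi|$; put $e=\tau/|\tau|$. Requiring $\eta_\bw$ to lie in a given unit cube confines each $e\cdot v_{w^i}$ to an interval of length $(\alpha^n|\tau|)^{-1}\ge N^{-n}$. By Lemma~\ref{lem:slopes}, applied to each row, the proportion of such words is $\lesssim N^{k\varepsilon n}(\alpha^n|\tau|)^{-k}$. All the $\eta_\bw$ lie in the ball about the origin of radius $3\alpha^n|\tau|\le3N^n$. The sum of $(1+|l|)^{-k}$ over the unit lattice cubes $l+[0,1]^k$ meeting this ball is $\lesssim1+n$. This proves \eqref{eq:sigma}.

\section{Iteration and proof of Theorem~\ref{thm:main}}\label{sec:iterate}
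The support of $\mu_n$ lies within distance $C(3\alpha)^n$ of $E$. Let $\mu$ be a weak limit point of the sequence $(\mu_n)$. It is a probability measure on $E$. The measure depends on $\varepsilon$, but the set does not.

\subsection*{Fourier decay}
Let $R=|\xi|\ge2$, and let $n_0\ge0$ be the least multiple of $r$ with $\beta^{n_0}|\tau|\le1$. Then $\beta^{n_0}R\ge\beta^r$. By \eqref{eq:param}, and because $0<\kappa\le1$, we have for $n\ge n_0$
\[
 (\alpha^nR)^{-k}=(\beta^nR)^{-\kappa}R^{-s/2},\qquad
 \beta^n|\tau|\le\min\{1,\beta^nR\}\le(\beta^nR)^\kappa.
\]
Thus \eqref{eq:step} and \eqref{eq:sigma} give
\begin{equation}\label{eq:each}
 |\widehat{\mu_{n_0}}(\xi)|+|\widehat{\mu_{n+r}}(\xi)-\widehat{\mu_n}(\xi)|\lesssim N^{(k+3)\varepsilon n}R^{-s/2},\qquad n\ge n_0.
\end{equation}
Let $n_1$ be the least multiple of $r$ with $\beta^{n_1}\le R^{-1-s/2}$. Then $n_0\le n_1\lesssim\log R$ and $N^{n_1}\le\beta^{-n_1}\lesssim R^{1+s/2}$. We use \eqref{eq:each} for $n<n_1$. For the remaining increments, \eqref{eq:step} and $\Sigma_n\le1$ give a total of at most a constant times
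\[
 \sum_{n\ge n_1}(N^{2\varepsilon}\beta)^nR\lesssim N^{2\varepsilon n_1}R^{-s/2},
\]
since $N^{2\varepsilon}\beta<1$. Altogether,
\begin{equation}\label{eq:decay}
 |\widehat\mu(\xi)|\lesssim R^{-s/2+(k+3)(1+s/2)\varepsilon}\log R.
\end{equation}
As $\varepsilon$ is arbitrary, $\dF E\ge s$.

\subsection*{Exact tilings}
Suppose that $s\in\{1,2\}$. Then $k=s$, $\alpha=1/N$ and $\beta=\alpha^2$. Take $c_a=a/q$, so that the intervals $S_a[0,q]$ tile $[0,q]$. Identity \eqref{eq:unity} holds almost everywhere with $r=1$, $h_r=1$ and $\chi=q^{-1}\mathbf 1_{[0,q]}$. Define the maps and measures as before. Each $\phi_\bw$ is now constant on a cube and zero outside it. Integrating by parts at most once in each variable gives \eqref{eq:plate} with $\prod_i(1+|\eta_i'|)^{-1}$ in place of $(1+|\eta'|)^{-k}$, and we modify $\Sigma_n$ accordingly. When $k=1$, nothing else changes.

When $k=2$ and $|\eta|<2|\tau|$, the proof of \eqref{eq:sigma} goes through with $(1+n)^2$ in place of $1+n$. If $|\eta|\ge2|\tau|$, assume that $|\eta_1|\ge|\eta_2|$. The first coordinate of $\eta_\bw$ then has size $\gtrsim\alpha^nR$. The second ranges over an interval of length at most $N^n$, and we apply Lemma~\ref{lem:slopes} to the second row only. This yields
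\[
 \Sigma_n\lesssim N^{2\varepsilon n}(\alpha^nR)^{-1}(1+\alpha^n|\tau|)^{-1},\qquad n\ge n_0.
\]
Hence $\beta^n|\tau|\Sigma_n\lesssim N^{2\varepsilon n}R^{-1}$. Also $\Sigma_{n_0}\lesssim N^{2\varepsilon n_0}R^{-1}$, because either $n_0=0$ or $\beta^{n_0}|\tau|>\beta$. So \eqref{eq:each} and \eqref{eq:decay} hold in this case too.

The system \eqref{eq:four} has the form \eqref{eq:ifs} with $k=m=1$, $N=4$, $\alpha=1/2$, $\beta=1/8$, $O=1$ and $u=1/4$. Its maps are contractions, and \eqref{eq:param} holds with $s=4/3$. The intervals $S_a[0,1]$ cover $[0,1]$ exactly twice, so \eqref{eq:unity} holds almost everywhere with $r=1$, $h_r=1$ and $\chi=\mathbf 1_{[0,1]}$. The argument for $k=1$ gives \eqref{eq:decay} for every $\varepsilon$. Here $\mu_n$ converges to the self-affine measure with equal weights.

\subsection*{Dimension and separation of the attractor}
By \eqref{eq:linear}, a cylinder of generation $n$ lies within $C\beta^n$ of a $k$-dimensional disc of radius $C\alpha^n$. It can therefore be covered by $\lesssim N^{kn}$ balls of radius $\beta^n$. There are $N^{kn}$ cylinders, and $N^{2kn}=\beta^{-sn}$. In all the cases above, we conclude that
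\[
 s\le\dF E\le\dH E\le s.
\]

Finally, we choose the vectors $b_\ba$ to obtain strong separation when $q$ is large. The projection of $E$ to $\R^k$ lies in $[0,2q]^k$. Put $H=\lfloor4N\alpha\rfloor+1\le5N\alpha$. Since the gaps between the $c_a$ are at least $1/(2q)$, the intervals $S_a[0,2q]$ and $S_{a'}[0,2q]$ are disjoint when $|a-a'|\ge H$. Thus distinct letters of $\mathcal A$ that are congruent modulo $H$ give disjoint cylinders.

By \eqref{eq:param}, $H^k\beta^m\le5^k\beta^{d-s}$, which tends to zero as $q\to\infty$. For large $q$, we can therefore assign to the $H^k$ residue classes points of the unit ball of $\R^m$ at mutual distance at least $6\beta$. Fix $\Lambda>2q\sqrt k/\beta$, and let $b_\ba$ be $\Lambda$ times the point assigned to the class of $\ba$. On $E$ we have $|\alpha(\ba\cdot x)u|<\beta\Lambda$, and hence $|y|\le\Lambda(1+\beta)/(1-\beta)\le2\Lambda$. It follows that $|y-b_\ba|<3\beta\Lambda$ on $T_\ba(E)$, so letters in different classes also give disjoint cylinders. Theorem~\ref{thm:main} is proved.\qed

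\section{Disjoint cones and proof of Theorem~\ref{thm:formula}}
The cylinder $T_w(E)$ lies in a strip of width $C\sigma_2(A_w)$. If a probability measure on $E$ has decay $|\xi|^{-z}$ with $0<z<1$, then \eqref{eq:slab} gives $\sum_{|w|=n}\sigma_2(A_w)^z\gtrsim1$ for all $n$. Hence $z\le t$, and $\dF E\le2t$.

For the converse, note that all four entries of $A_w$ are comparable to $\sigma_1(A_w)$ for every non-empty word, because the first and last factors have positive entries. Let $I_w$ be the arc of unit vectors in $A_wQ$. Then
\begin{equation}\label{eq:cones}
 |A_wx|\asymp|A_w^{\mathsf T}x|\asymp\sigma_1(A_w)|x|\quad(x\in Q),\qquad
 |I_w|\asymp\frac{\sigma_2(A_w)}{\sigma_1(A_w)}.
\end{equation}
Two arcs $I_w$, $I_{w'}$ are disjoint unless one word is a prefix of the other. This plays the role of Lemma~\ref{lem:slopes}. It also shows that $\sum_{|w|=n}\sigma_2(A_w)$ decays exponentially, so $t\le1$. Since $K\ge2$ and $\sigma_2$ is supermultiplicative, $t>0$.

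Fix $0<z<t$ so close to $t$ that \eqref{eq:thin} holds with $z$ in place of $t$. Applying $A_w$ to $(1,1)$ shows that $\sigma_1(A_w)\ge\prod_j\ell(A_{w_j})$. Consequently,
\[
 \epsilon_r:=\max_{|w|=r}\frac{\sigma_2(A_w)^{2z-1}}{\sigma_1(A_w)^3}
 =\max_{|w|=r}\frac{|\det A_w|^{2z-1}}{\sigma_1(A_w)^{2z+2}}\longrightarrow0.
\]
There are arbitrarily large $r$ with $\sum_{|w|=r}\sigma_2(A_w)^z\ge1$, since otherwise the series defining $t$ would converge at every exponent above $z$. For such an $r$, choose probabilities $p_w\le\sigma_2(A_w)^z$ on the words of length $r$. Let $\mu=\sum_{|w|=r}p_w(T_w)_\#\mu$ be the associated self-affine measure.

\subsection*{Decay inside a cone}
We need a substitute for \eqref{eq:plate}. We obtain it from a Sobolev norm localised to a cone, in the spirit of \cite{AGT}. Put $Q'=\bigcup_iA_i^{\mathsf T}Q$. Let $0\le\omega\le1$ be smooth away from the origin, homogeneous of degree zero, supported in $Q$ and equal to $1$ on a conic neighbourhood of $Q'$. Let $\vartheta$ be smooth and non-increasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $L\ge1$, set
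\[
 W_L(\zeta)=\omega(\zeta)|\zeta|^2\vartheta(|\zeta|/L),\qquad
 \mathcal E_L=\int|\widehat\mu|^2W_L\dd\zeta<\infty.
\]
A dyadic decomposition gives $|\widehat{W_L}(x)|\lesssim|x|^{-4}$, uniformly in $L$. Expand $|\widehat\mu|^2$ using the invariance of $\mu$. By strong separation, the off-diagonal terms contribute at most a constant $C_r$ independent of $L$. The diagonal terms equal
\[
 \sum_{|w|=r}\frac{p_w^2}{|\det A_w|}\int|\widehat\mu(\zeta)|^2\,W_L\bigl((A_w^{\mathsf T})^{-1}\zeta\bigr)\dd\zeta.
\]
The integrands are supported in the cones $A_w^{\mathsf T}Q\subset Q'$, which meet only at the origin. On such a cone, \eqref{eq:cones} gives $|\zeta|\le|(A_w^{\mathsf T})^{-1}\zeta|\lesssim|\zeta|/\sigma_1(A_w)$, so that $W_L((A_w^{\mathsf T})^{-1}\zeta)\lesssim\sigma_1(A_w)^{-2}W_L(\zeta)$. Therefore
\[
 \mathcal E_L\le C\epsilon_r\mathcal E_L+C_r,
\]
with $C$ independent of $r$ and $L$. Fix $r$ with $C\epsilon_r\le1/2$; constants may now depend on $r$. Letting $L\to\infty$, we get $\int|\widehat\mu(\zeta)|^2\omega(\zeta)|\zeta|^2\dd\zeta<\infty$.

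If $\phi\in C_c^\infty(\R^2)$ equals $1$ on $E$, then $\widehat\mu=\widehat\mu*\widehat\phi$, and so $|\widehat\mu|^2\lesssim|\widehat\mu|^2*|\widehat\phi|$. The rapid decay of $\widehat\phi$ and the symmetry of $|\widehat\mu|$ now give
\begin{equation}\label{eq:conedecay}
 |\widehat\mu(\zeta)|\lesssim(1+|\zeta|)^{-1},\qquad\zeta\in Q'\cup(-Q').
\end{equation}

\subsection*{Decay in every direction}
Let $R=|\xi|\ge2$. Let $\mathcal W$ consist of the words, of length divisible by $r$, at which $\sigma_2(A_w)\le1/R$ holds for the first time among such lengths. These words have length $\lesssim\log R$ and satisfy $\sigma_2(A_w)\asymp1/R$. By supermultiplicativity, each has probability at most $R^{-z}$. Hence
\[
 |\widehat\mu(\xi)|\le R^{-z}\sum_{w\in\mathcal W}|\widehat\mu(A_w^{\mathsf T}\xi)|.
\]
Write $w^-$ for $w$ with its last letter removed. For each length, at most $K$ words have $I_{w^-}\cap\xi^\perp\ne\varnothing$, so these words contribute $\lesssim\log R$ to the sum. For any other word, $\xi\cdot A_{w^-}x$ has constant sign on $Q\setminus\{0\}$. Then $A_{w^-}^{\mathsf T}\xi\in\pm Q$ and $A_w^{\mathsf T}\xi\in\pm Q'$, so \eqref{eq:conedecay} applies.

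By \eqref{eq:cones}, every $e\in I_w$ satisfies $\sigma_1(A_w)|\xi\cdot e|\lesssim|A_w^{\mathsf T}\xi|$. Also $\sigma_1(A_w)\le1$ and $\sigma_1(A_w)\asymp(R|I_w|)^{-1}$. Since the arcs $I_w$, $w\in\mathcal W$, are disjoint,
\[
 \sum_{w\in\mathcal W}\frac1{1+|A_w^{\mathsf T}\xi|}
 \lesssim\sum_{w\in\mathcal W}\int_{I_w}\frac{R\dd e}{1+|\xi\cdot e|}
 \le\int_{S^1}\frac{R\dd e}{1+|\xi\cdot e|}\lesssim\log R.
\]
Thus $|\widehat\mu(\xi)|\lesssim R^{-z}\log R$. Letting $z\to t$ gives $\dF E\ge2t$.

\subsection*{An open set of examples}
We arrange the cylinders along rays from a common centre, as in the packing lemma of \cite{Vergara}. Let $u_i$ be the unit vector with angle $\pi/8+i\pi/(4K)$, for $1\le i\le K$. Let $A_i$ have eigenvalue $1/4$ along $u_i$ and $1/(40K)$ along $u_i^\perp$, and let $b_i=u_i/2$. These matrices are symmetric, with positive entries and $\ell(A_i)>1/30$. The map $T_i$ sends the closed unit disc into its interior. Both the image of the disc and the cone $A_iQ$ lie within angle $3/(10K)<\pi/(8K)$ of $u_i$, and the image avoids the origin. The three separation hypotheses follow, and they persist under small perturbations.

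For all systems close enough to this one, we have $\ell(A_i)>1/30$, $|\det A_i|<1/K$ and $\sigma_2(A_i)>1/(50K)$. For large $K$, it follows that $1\ge t\ge\log K/\log(50K)\ge3/4$, and then
\[
 |\det A_i|^{2t-1}\le K^{-1/2}<30^{-4}\le\ell(A_i)^{2t+2}.
\]
This is \eqref{eq:thin}, and Theorem~\ref{thm:formula} is proved.\qed

\begin{thebibliography}{99}
\bibitem{AGT} A. Avila, S. Gou\"ezel and M. Tsujii, \emph{Smoothness of solenoidal attractors}, Discrete Contin. Dyn. Syst. 15 (2006), 21--35.
\bibitem{BY} A. Banaji and H. Yu, \emph{Fourier transform of nonlinear images of self-similar measures: quantitative aspects}, arXiv:2503.07508.
\bibitem{BHR} B. B\'ar\'any, M. Hochman and A. Rapaport, \emph{Hausdorff dimension of planar self-affine sets and measures}, Invent. Math. 216 (2019), 601--659.
\bibitem{BD} J. Bourgain and S. Dyatlov, \emph{Fourier dimension and spectral gaps for hyperbolic surfaces}, Geom. Funct. Anal. 27 (2017), 744--771.
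\bibitem{Falconer} K. J. Falconer, \emph{The Hausdorff dimension of self-affine fractals}, Math. Proc. Cambridge Philos. Soc. 103 (1988), 339--350.
\bibitem{Fraser} J. M. Fraser, \emph{Quantitative flatness and obstructions in Fourier analysis}, arXiv:2606.13170.
\bibitem{FHK} J. M. Fraser, T. L. J. Harris and N. G. Kroon, \emph{On the Fourier dimension of $(d,k)$-sets and Kakeya sets with restricted directions}, Math. Z. 301 (2022), 2497--2508.
\bibitem{FH} R. Fraser and K. Hambrook, \emph{Explicit Salem sets in $\R^n$}, Adv. Math. 416 (2023), 108901.
\bibitem{HL} I. Hueter and S. P. Lalley, \emph{Falconer's formula for the Hausdorff dimension of a self-affine set in $\R^2$}, Ergodic Theory Dynam. Systems 15 (1995), 77--97.
\bibitem{JS} T. Jordan and T. Sahlsten, \emph{Fourier transforms of Gibbs measures for the Gauss map}, Math. Ann. 364 (2016), 983--1023.
\bibitem{Kahane} J.-P. Kahane, \emph{Some Random Series of Functions}, 2nd ed., Cambridge University Press, 1985.
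\bibitem{Kaufman} R. Kaufman, \emph{On the theorem of Jarn\'ik and Besicovitch}, Acta Arith. 39 (1981), 265--267.
\bibitem{LSX} C.-K. Lai, R. Shi and Y.-H. Xie, \emph{A new type of deterministic Salem sets and its spectrality}, arXiv:2609.22772.
\bibitem{LeS} F. Lequen and T. Sahlsten, \emph{Quantitative Fourier decay for Patterson--Sullivan measures of dimension larger than $1/2$}, arXiv:2607.18010.
\bibitem{LS} J. Li and T. Sahlsten, \emph{Fourier transform of self-affine measures}, Adv. Math. 374 (2020), 107349.
\bibitem{Mattila} P. Mattila, \emph{Fourier Analysis and Hausdorff Dimension}, Cambridge University Press, 2015.
\bibitem{Maynard} J. Maynard, \emph{Primes with restricted digits}, Invent. Math. 217 (2019), 127--218.
\bibitem{Oberlin} D. M. Oberlin, \emph{Restricted Radon transforms and unions of hyperplanes}, Rev. Mat. Iberoam. 22 (2006), 977--992.
\bibitem{Orponen} T. Orponen, \emph{A note on higher integrability of projections}, Bull. Lond. Math. Soc. 57 (2025), 3699--3708.
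\bibitem{Sahlsten} T. Sahlsten, \emph{Fourier transforms and iterated function systems}, arXiv:2311.00585.
\bibitem{Salem} R. Salem, \emph{On singular monotonic functions whose spectrum has a given Hausdorff dimension}, Ark. Mat. 1 (1951), 353--365.
\bibitem{Shmerkin} P. Shmerkin, \emph{On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions}, Ann. of Math. (2) 189 (2019), 319--391.
\bibitem{Solomyak} B. Solomyak, \emph{Fourier decay for homogeneous self-affine measures}, J. Fractal Geom. 9 (2022), 193--206.
\bibitem{Vergara} V. Vergara, \emph{Failure of endpoint integrability for orthogonal projections of Frostman measures}, arXiv:2611.39102.
\end{thebibliography}
\end{document}
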